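# The Telescopic Tate Ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the telescope conjecture fails rationally. At every prime and every height $n\ge2$, the Tate ring that attaches the $T(n)$-local category to the lower heights has rational homotopy of dimension $2^{\aleph_0}$ in each positive odd degree.

## 1. Introduction

Fix a prime $p$ and a height $n\ge1$. Let $\mathcal T=L_n^f\mathrm{Sp}_{(p)}$ be the localization of the stable homotopy category at the corresponding point of its Balmer spectrum. The spectrum of $\mathcal T$ is a chain of $n+1$ points, and its Bousfield completion along the closed point $Y$ is the $T(n)$-local category.

Balmer and Sanders [BS] prove that specializations into a Thomason subset pass through the support of its Tate ring. In our situation this ring is
$$\mathbb t_Y=L_{n-1}^f\mathbb S_{T(n)}.$$
Among their examples is the $E(n)$-local category, which has the same spectrum. Its Tate ring $L_{n-1}\mathbb S_{K(n)}$ is supported on the whole complement of $Y$. There is a ring map
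$$L_{n-1}^f\mathbb S_{T(n)}\longrightarrow L_{n-1}\mathbb S_{K(n)},\tag{1.1}$$
so $\mathbb t_Y$ has that support too. Supports therefore cannot distinguish the two gluings.

The $K(n)$-local side has strong finiteness properties. Barthel, Schlank, Stapleton and Weinstein [BSSW] computed the stalk of its Tate ring at the generic point:
$$\pi_*\mathbb S_{K(n)}\otimes\mathbb Q\cong\Lambda_{\mathbb Q_p}(\zeta_1,\dots,\zeta_n),\qquad|\zeta_i|=1-2i.\tag{1.2}$$
Recent preprints prove that each $\pi_d\mathbb S_{K(n)}$ is finitely generated over $\mathbb Z_p$ [O2], and that the spectrum of the dualizable $K(n)$-local spectra is again a chain [O1, Ma].

The two completions differ for $n\ge2$, by the disproof of the telescope conjecture due to Burklund, Hahn, Levy and Schlank [BHLS]. That paper also announces joint work with Carmeli and Yanovski, showing that the telescope of a finite spectrum of type $n$ has an infinitely generated homotopy group. Such a telescope is killed by a power of $p$ and lives over the closed point. This leaves the following problem.

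**1.3. Question.** *Does the failure of the telescope conjecture reach the Tate ring? Is (1.1) an equivalence, at least at the generic point?*

Our main theorem answers this.

**1.4. Theorem** (Theorem 6.3). *Let $p$ be any prime, let $n\ge2$, and let $d>0$ be odd. Then $\pi_d\mathbb S_{T(n)}$ contains elements of arbitrarily large finite order, and*
$$\dim_{\mathbb Q_p}\big(\pi_d\mathbb S_{T(n)}\otimes\mathbb Q\big)=2^{\aleph_0}.$$

By (1.2), all these rational classes vanish $K(n)$-locally. The generic stalk of $\mathbb t_Y$ is thus neither degreewise finite nor bounded above. In particular, $\mathbb t_Y$ has no decomposition of the kind proposed in Hopkins's chromatic splitting conjecture.

The telescope conjecture holds for $MU$, which is the colimit of Ravenel's spectra $\mathbb S=X(1)\to X(2)\to\cdots$. No finite stage removes our classes. Part of the same argument applies to the spectrum $y(n)$, which Mahowald, Ravenel and Shick [MRS] proposed as a counterexample.

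**1.5. Theorem** (Theorems 7.3 and 7.4). *Let $n\ge2$. For every $m\ge 1$ and every odd $d>0$, the kernel of $\pi_dL_{T(n)}X(m)\to\pi_dL_{K(n)}X(m)$ has uncountable $\mathbb Z_p$-rank. Moreover, $L_{T(n)}y(n)$ is not $K(n)$-local.*

Our classes come from the circle group $\mathbb T$. The cyclotomic extensions of $\mathbb S_{T(n)}$ provide ring maps $\theta_j\colon\mathbb S^{h\mathbb T}\to\mathbb S_{T(n)}$. We prove that, with finite coefficients and in large degrees, a class detected in $\mathrm{THH}(BP\langle n-1\rangle)^{hC_{p^l}}$ is detected by $\theta_j$ for all large $j$. We then show by counting that circle transfers supply infinitely many such classes of any prescribed order. Infinite $p$-adic sums of these torsion classes have infinite order.

The proof relies on cyclotomic redshift [BCSY], on the work of Hahn and Wilson [HW], and on the Adams operations and boundedness theorem of [BHLS]. The strategy of using boundedness to compare the Adams action with the trivial action is also taken from [BHLS]. We do not determine the rational homotopy in the remaining degrees, nor the Balmer spectrum of the dualizable $T(n)$-local spectra.

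**Outline of the paper:** We construct the classes in Section 2 and collect the input from $K$-theory in Section 3. The detection theorem is proved in Section 4 and the counting argument in Section 5. We deduce the main theorem in Section 6. Section 7 treats $X(m)$ and $y(n)$.

## 2. The cyclotomic tower and the circle transfer

**2.1. Notation.** From now on $n\ge2$ and $h=n-1$. Spectra are $p$-local, and $\mathrm{TR}$ and $\mathrm{TC}$ are $p$-completed. A spectrum is *$b$-truncated* if its homotopy vanishes above degree $b$. This property passes to limits, in particular to homotopy fixed points. If $V$ is finite of type $n$ with $v_n$-self map $v$, then $V\otimes L_{T(n)}X\simeq v^{-1}V\otimes X$ for all $X$.

**2.2. Recollection.** Carmeli, Schlank and Yanovski [CSY] construct $(\mathbb Z/p^r)^\times$-Galois extensions $\mathbb S_{T(n)}[\omega_{p^r}]$ of $\mathbb S_{T(n)}$, at every positive height. Their $K(n)$-localizations correspond to a character of the Morava stabilizer group that sends a central element $\ell\in\mathbb Z_p^\times$ to $\ell^{\pm n}$.

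Let $\Delta\subset\mathbb Z_p^\times$ be the torsion subgroup. Taking $\Delta$-fixed points gives Galois extensions $\Omega_j^{(n)}$ of $\mathbb S_{T(n)}$ with cyclic group of order $p^j$. We identify this group with $C_{p^j}\subset\mathbb T$ by sending a topological generator $\gamma$ of $\mathbb Z_p^\times/\Delta$ to $e^{2\pi i/p^j}$. The generator is chosen in Notation 3.4.

**2.3. Definition.** Give $\mathbb S$ the trivial $\mathbb T$-action. Restriction and the unit define
$$\theta_j\colon\ \mathbb S^{h\mathbb T}\longrightarrow\mathbb S^{hC_{p^j}}\longrightarrow(\Omega_j^{(n)})^{hC_{p^j}}\simeq\mathbb S_{T(n)}.$$

**2.4. Definition.** Let $\lambda$ be the standard character of $\mathbb T$. Consider the genuine $\mathbb T$-spectrum $\mathcal E_a=\Sigma^\infty_+S(\infty\lambda^{p^a})$, which comes from the universal space for the subgroups of $C_{p^a}$.

Fix an odd integer $d>0$. The Adams isomorphism gives
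$$\pi_d^{\mathbb T}(\mathcal E_0)\cong\pi_{d-1}\Sigma^\infty_+B\mathbb T.$$
Choose an element $\nu_0$ of infinite order. Its Hurewicz image is $c$ times a generator of $H_{d-1}(B\mathbb T)$, with $c\ne0$. Pulling back along $z\mapsto z^{p^a}$ gives classes
$$\nu_a\in\pi_d^{\mathbb T}(\mathcal E_a),\qquad a\ge0.$$
We use the same name for their images in $\pi_d^{\mathbb T}(\mathcal E_l)$ for $l\ge a$, and in $\pi_d\mathbb S^{h\mathbb T}$.

**2.5. Remark.** Each $\theta_j(\nu_a)$ is torsion. Indeed, it comes from $\pi_d^{C_{p^j}}(\mathbb S)$, which is finite by the tom Dieck splitting. For $d=1$ these classes are analogues of the elements $dV^r(1)$ in the de Rham–Witt complex of $\mathbb Z_{(p)}$ [HM].

## 3. Input from algebraic $K$-theory

**3.1. Recollection.** Let $R$ be the $\mathbb E_3$-$MU$-algebra form of $BP\langle h\rangle$ constructed in [HW], and let $P=\mathrm{THH}(R/MU)$. We use the following theorems, stated in the introduction of that paper.

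(a) For $V$ finite of type $n$, the Frobenius $V\otimes\mathrm{THH}(R)\to V\otimes\mathrm{THH}(R)^{tC_p}$ has bounded above fiber.

(b) The ring $P_*$ is polynomial over $\mathbb Z_{(p)}[v_1,\dots,v_h]$ on generators of even degree, one of which is $\sigma^2v_n$. There is an isomorphism of graded $\mathbb Z_{(p)}[v_1,\dots,v_h]$-algebras $\pi_*P^{h\mathbb T}\cong P_*[[t]]$. Here $t$ is the complex orientation, and $v_n$ maps to $t\cdot\sigma^2v_n$.

**3.2. Recollection.** Write $\mathcal K=L_{T(n)}K$. By purity [LMMT, Theorem A], $\mathcal K$ inverts the maps of $\mathbb E_1$-rings that are both $T(h)$-equivalences and $T(n)$-equivalences.

Cyclotomic redshift [BCSY] gives, for every $T(h)$-local commutative ring spectrum $Q$, a $(\mathbb Z/p^r)^\times$-equivariant equivalence of $\mathcal K(Q)$-algebras
$$\mathcal K(Q[\omega_{p^r}])\simeq\mathcal K(Q)[\omega_{p^r}].$$
The extension on the left has height $h$ and the one on the right has height $n$.

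**3.3. Recollection.** By [BHLS], the $p$-completion of $R$ has a locally unipotent $\mathbb Z$-action by $\mathbb E_1$-automorphisms. We suppress this completion, which affects neither $\mathcal K(R)$ nor $\mathrm{THH}(R)$ with finite coefficients. Put
$$R_k=R^{hp^k\mathbb Z}\qquad\text{and}\qquad B_k=\mathcal K(R_k).$$
After replacing $\mathbb Z$ by a subgroup of $p$-power index, the following hold.

(a) There is an equivariant equivalence of $\mathbb E_1$-rings $L_{T(h)}R\simeq E_h^{h(\mu_{p^h-1}\rtimes\widehat{\mathbb Z})}$. Here $E_h$ is Lubin–Tate theory over $\overline{\mathbb F}_p$, the group $\widehat{\mathbb Z}$ lifts the Galois group of $\mathbb F_p$, and $\mathbb Z$ acts through a central element $\ell\in\mathbb Z_p^\times$ of infinite order [BHLS, Theorem 5.4].

(b) For $W$ finite of type $n+1$, there is an integer $b$ such that $W\otimes\mathrm{TR}(R_k)$ is $b$-truncated for all large $k$.

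(c) No $B_k$ is $K(n)$-local [BHLS, Theorem A].

Statement (b) follows from [BHLS, Theorem C]. That theorem says that, for large $k$, the spectrum $\mathrm{THH}(R_k)$ is bounded below, $W\otimes\mathrm{TR}(R_k)$ is bounded, and $W\otimes\mathrm{THH}(R_k)\simeq W\otimes\mathrm{THH}(R^{B\mathbb Z})$ as cyclotomic spectra. The last object does not depend on $k$.

**3.4. Notation.** Since $h\ge1$, the image of $\ell$ in $\mathbb Z_p^\times/\Delta$ under the cyclotomic character of height $h$ is non-trivial. This is where we use $n\ge2$. Choose $\gamma$ so that this image is $\gamma^{p^w}$ for some $w\ge0$.

Let $\mathbb W_j$ be the spherical Witt vectors of the field with $p^{p^j}$ elements. This is a finite free $\mathbb S_p^\wedge$-module.

Given $k$ and $l$, the group $H=p^k\mathbb Z/p^{k+l}\mathbb Z$ acts on $R_{k+l}$. We identify $H$ with $C_{p^l}$ by sending $p^k$ to $e^{2\pi i/p^l}$. An $H$-equivariant map is *unital* if it commutes equivariantly with the unit maps from $\mathbb S$.

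**3.5. Lemma.** *Let $j=w+k+l$. There is a unital $H$-equivariant map*
$$\Omega_j^{(n)}\longrightarrow\mathcal K(R_{k+l}\otimes\mathbb W_j).$$

*Proof.* Let $\mathbf p=p$ if $p$ is odd, and $\mathbf p=4$ if $p=2$. Cyclotomic redshift gives an equivariant ring map
$$\mathbb S_{T(n)}[\omega_{\mathbf pp^j}]\to\mathcal K(\mathbb S_{T(h)}[\omega_{\mathbf pp^j}]).$$
We have $\mathbb S_{T(h)}[\omega_{\mathbf pp^j}]\simeq\Omega_j^{(h)}[\omega_{\mathbf p}]$. Cyclotomic redshift for $\Omega_j^{(h)}$ therefore identifies the $\Delta$-fixed points of the target with $\mathcal K(\Omega_j^{(h)})$. We obtain an equivariant ring map $\Omega_j^{(n)}\to\mathcal K(\Omega_j^{(h)})$.

A character of order $p^j$ vanishes on $\mu_{p^h-1}\rtimes p^j\widehat{\mathbb Z}$. By 3.3(a) there is thus a $\mathbb Z$-equivariant ring map
$$\Omega_j^{(h)}\to E_h^{h(\mu_{p^h-1}\rtimes p^j\widehat{\mathbb Z})}\simeq L_{T(h)}R\otimes\mathbb W_j.$$
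On the source, $1\in\mathbb Z$ acts as $\gamma^{p^w}$, so $p^k\mathbb Z$ acts through $H=C_{p^l}\subset C_{p^j}$. Hence the map lifts to an $H$-equivariant ring map $\Omega_j^{(h)}\to L_{T(h)}(R_{k+l}\otimes\mathbb W_j)$.

Now apply $\mathcal K$. Purity removes $L_{T(h)}$, because $R_{k+l}\otimes\mathbb W_j$ and its $T(h)$-localization are both $T(n)$-acyclic. ∎

**3.6. Lemma.** *Let $W$ and $b$ be as in 3.3(b). Then $W\otimes\mathrm{TC}(R_k\otimes\mathbb W_j)$ is $b$-truncated for all large $k$ and all $j$.*

*Proof.* We work $p$-adically. By étaleness, $\mathrm{THH}(\mathbb W_j)\simeq\mathbb W_j$ with trivial action. The canonical map $\mathbb W_j\to\mathbb W_j^{tC_p}$ is an equivalence by the Segal conjecture. So the Frobenius is this map preceded by a ring endomorphism $\sigma$ of $\mathbb W_j$. The endomorphism $\sigma$ is invertible, as one sees on $\pi_0$.

For $X=\mathrm{THH}(R_k)$, the spectrum $\mathrm{TR}(X)$ is the limit of the zigzag
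$$X\xrightarrow{\varphi}X^{tC_p}\leftarrow X^{hC_p}\xrightarrow{\varphi}(X^{tC_p})^{hC_p}\leftarrow\cdots.$$
The zigzag for $X\otimes\mathbb W_j$ is obtained by tensoring with $\mathbb W_j$ and replacing $\varphi$ by $\varphi\otimes\sigma$. Applying suitable powers of $\sigma$ to its terms removes this twist. Thus $\mathrm{TR}(R_k\otimes\mathbb W_j)$ is a finite sum of copies of $\mathrm{TR}(R_k)$. Finally, $\mathrm{TC}$ is the fiber of an endomorphism of $\mathrm{TR}$. ∎

## 4. The detection theorem

In this section $V$ is a connective finite spectrum of type $n$, and $H=C_{p^l}$. We call a connective ring *$\pi$-finite* if the sum of its homotopy groups is a finite $p$-group.

**4.1. Lemma.** *Let $x\in\pi_q(V\otimes\mathrm{THH}(R))^{hH}$ be non-zero. There is a map $\rho\colon R\to R'$ to a $\pi$-finite $\mathbb E_1$-ring such that $x$ remains non-zero in $\pi_q(V\otimes\mathrm{THH}(R'))^{hH}$.*

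*Proof.* Put $Z_s=\tau_{\le s}(V\otimes\mathrm{THH}(R))$. The homotopy groups of $Z_s^{hH}$ are finite, so there is no $\lim^1$ term, and $x$ is non-zero in $Z_s^{hH}$ for some $s$.

Let $M=\mathrm{Tot}_r(\mathbb F_p^{\otimes\bullet+1})$. This is a connective commutative ring spectrum with finite homotopy groups. The fiber of its unit is $I^{\otimes(r+1)}$, where $I$ is the fiber of $\mathbb S\to\mathbb F_p$. Since $\tau_{\le s}V$ is a finite extension of $\mathbb F_p$-modules, the map $I^{\otimes(r+1)}\otimes V\to\tau_{\le s}V$ vanishes for large $r$. Then $V\to\tau_{\le s}V$ extends over $V\otimes M$.

Using the equivariant augmentation $\mathrm{THH}(M)\to M$, we factor the truncation map equivariantly as
$$V\otimes\mathrm{THH}(R)\to V\otimes\mathrm{THH}(R\otimes M)\to V\otimes M\otimes\mathrm{THH}(R)\to Z_s.$$
Let $R'=\tau_{\le s}(R\otimes M)$. Replacing $R\otimes M$ by $R'$ does not change the $s$-truncation of the second term. Hence the map to $Z_s$ factors through $V\otimes\mathrm{THH}(R')$. ∎

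The next construction takes the trace of the monodromy of a local system on the circle. Its equivariance under rotation is a familiar feature of the Chern character [TV].

**4.2. Lemma.** *Let $\rho\colon R\to R'$ be a map to a $\pi$-finite $\mathbb E_1$-ring. For all large $k$ and all $j$, there is a unital $H$-equivariant map*
$$\mathrm{TC}(R_{k+l}\otimes\mathbb W_j)\longrightarrow\mathrm{THH}(R').$$
*Here $H$ acts on the source by Adams operations and on the target through $H\subset\mathbb T$.*

*Proof.* As a $p$-local $\mathbb E_1$-ring, $R$ has finitely many cells in each dimension. So there are only finitely many homotopy classes of ring maps $R\to R'$. Consequently $\rho$ is equivariant for some subgroup $p^{k_0}u\mathbb Z$, with $u$ prime to $p$, acting trivially on $R'$. For $k\ge k_0$ we get $H$-equivariant ring maps
$$R_{k+l}\to R^{hp^{k+l}u\mathbb Z}\to(R')^{hp^{k+l}u\mathbb Z}\xleftarrow{\ \simeq\ }(R')^{hp^{k+l}\mathbb Z}=R'\otimes\mathbb S^C.$$
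Here $C=\mathbb R/p^{k+l}\mathbb Z$, on which $H$ acts by rotation. The backward map is an equivalence because it is induced by a map of circles of degree $u$.

Evaluation at the base point gives a map of commutative rings $\mathbb S^C\to\mathbb S^{LC}$, where $LC$ is the free loop space. It extends to a $\mathbb T$-equivariant map $\mathrm{THH}(\mathbb S^C)\to\mathbb S^{LC}$, which is also $H$-equivariant by naturality. Restrict to the space $O\subset LC$ of constant-speed loops of degree $\epsilon$, for a fixed sign $\epsilon=\pm1$. This is a $\mathbb T$-torsor. With $R''=R'\otimes\mathbb W_j$ we obtain unital $H$-equivariant maps
$$\mathrm{TC}(R''\otimes\mathbb S^C)\to\mathrm{THH}(R''\otimes\mathbb S^C)^{h\mathbb T}\to(\mathrm{THH}(R'')\otimes\mathbb S^O)^{h\mathbb T}\simeq\mathrm{THH}(R'').$$
Rotating the target of a loop in $O$ amounts to rotating its source. So for one of the two signs $\epsilon$, the resulting $H$-action on $\mathrm{THH}(R'')$ is the standard one.

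Finally, $\mathrm{THH}(R'')\simeq\mathrm{THH}(R')\otimes\mathbb W_j$, and we apply a retraction of the unit of $\mathbb W_j$. ∎

**4.3. Theorem** (Detection). *There is an integer $b$, depending only on $V$, with the following property. Let $q>b$, and suppose that $x\in\pi_q(V\otimes\mathbb S^{h\mathbb T})$ has non-zero image in $\pi_q(V\otimes\mathrm{THH}(R))^{hC_{p^l}}$ for some $l$. Then $\theta_j(x)\ne0$ for all large $j$. More precisely, for each $k_1$, the image of $\theta_j(x)$ in $\pi_q(V\otimes B_{k_1})$ is non-zero for all large $j$.*

*Proof.* Let $v$ be a $v_n$-self map of $V$, and let $b$ be the bound in 3.3(b) for $W=V/v$. Take $k\ge k_1$ large, and put
$$j=w+k+l,\qquad X=\mathrm{TC}(R_{k+l}\otimes\mathbb W_j).$$
By Lemmas 4.1 and 4.2, the image of $x$ in $\pi_q(V\otimes X)^{hH}$ is non-zero.

The cofiber of $V\otimes X\to v^{-1}V\otimes X$ is a filtered colimit of extensions of the spectra $\Sigma^{-i|v|}W\otimes X$ with $i\ge1$. It is $b$-truncated by Lemma 3.6, and so are its homotopy fixed points. Since $q>b$, the image of $x$ in $\pi_q(V\otimes L_{T(n)}X)^{hH}$ is still non-zero.

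Lemma 3.5 and the cyclotomic trace give a unital equivariant map $\Omega_j^{(n)}\to L_{T(n)}X$. Our non-zero class is therefore the image of $\theta_j(x)$ under
$$\mathbb S_{T(n)}=(\Omega_j^{(n)})^{hC_{p^j}}\to(\Omega_j^{(n)})^{hH}\to(L_{T(n)}X)^{hH}.$$
This composite is the $T(n)$-localization of the unit map. Hence it factors through $B_k$, and so through $B_{k_1}$. ∎

## 5. Counting transfers

The classes $\nu_a$ have odd degree, so they vanish in the even ring $P^{h\mathbb T}$. We detect them instead in $\mathcal E_l\otimes P$. We then show that, for $\mathrm{THH}(R)$, removing $\mathcal E_l$ loses only a bounded number of classes.

**5.1. Hypothesis.** Fix $e\ge0$, and recall $c$ from Definition 2.4. By the periodicity theorem (see [HS, §4]), we can choose a connective generalized Moore spectrum $V_0$ with
$$MU_*V_0=MU_*/J,\qquad J=(p^{i_0},v_1^{i_1},\dots,v_h^{i_h}),\qquad p^ec\not\equiv0\pmod{p^{i_0}},$$
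and a self map $v$ that induces multiplication by $v_n^s$.

Let $F$ be a finite skeleton of $MU$, let $V=V_0\otimes F$, and let $\iota\colon\mathbb S\to V$ be the bottom cell. Until Section 7 the case $F=\mathbb S$ suffices.

We regard $\mathrm{THH}(R)$ as a genuine cyclotomic spectrum.

**5.2. Lemma.** *Fix $N\ge0$ and put $q=d+N|v|$. The classes $p^ev^N\iota\nu_a$ with $a\le l$ generate a subgroup of $\pi_q^{\mathbb T}(\mathcal E_l\otimes V\otimes\mathrm{THH}(R))$ whose order tends to infinity with $l$.*

*Proof.* Let $I_n=(p,v_1,\dots,v_h)$, and put
$$A=\pi_*P^{h\mathbb T},\qquad\bar A=A/J,\qquad A_0=A/I_n,\qquad\varepsilon=p^{i_0-1}v_1^{i_1-1}\cdots v_h^{i_h-1}.$$
The description of $A$ in 3.1(b) gives the following facts.

- The generators of $J$ form a regular sequence on $A$.
- The annihilator of $I_n$ in $\bar A$ is $\varepsilon\bar A\cong A_0$.
- Both $\bar A$ and $\bar A/\varepsilon$ have finite filtrations with quotients $A_0$.
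- The ring $A_0$ is a graded domain with a $t$-adic valuation, and $\mathrm{val}(v_n)=1$.

Let $t_a=[p^a](t)$. Modulo $I_n$, the $p$-series is a power series in $z^{p^n}$ whose first coefficient is a unit times $v_n$. Thus, in $A_0$,
$$\mathrm{val}(t_{a+1})=1+p^n\,\mathrm{val}(t_a).$$
In particular, $t_l$ is a non-zero-divisor on $A_0$, on $\bar A$, and on $\bar A/\varepsilon$.

Regard $P$ as a Borel complete $\mathbb T$-spectrum. The cofiber of $\mathcal E_l\to\mathbb S$ is $S^{\infty\lambda^{p^l}}$, and tensoring with it inverts the Euler class $t_l$. Hence
$$\pi_*^{\mathbb T}(\mathcal E_l\otimes V_0\otimes P)\cong\big(\bar A[t_l^{-1}]/\bar A\big)_{*+1}.$$
We map to this group using $\mathrm{THH}(R)\to P$ and the multiplication $F\otimes P\to P$.

The same calculation for $MU$ with trivial action represents $\nu_0$ by $f(t)$, for some $f\in z^{-1}MU_*[z^{-1}]$. Mapping to ordinary homology shows that the coefficient of $z^{-(d+1)/2}$ is $\pm c$. By naturality, $\nu_a$ is represented by $f(t_a)$. So our classes map to $p^ev_n^{sN}f(t_a)$.

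The polynomial $p^ef$ is non-zero over $\bar A$, and $I_n$ is nilpotent there. Choose a monomial $y$ in $p,v_1,\dots,v_h$ of maximal length with $yp^ef\ne0$. Its coefficients are killed by $I_n$, so
$$yp^ef=\varepsilon g\qquad\text{with }0\ne g\in z^{-1}A_0[z^{-1}].$$
Multiplication by $\varepsilon$ embeds $A_0[t_l^{-1}]/A_0$ in $\bar A[t_l^{-1}]/\bar A$, because $t_l$ is a non-zero-divisor on $\bar A/\varepsilon$.

Let $o\ge1$ be the order of the pole of $g$. For $a\ge a_0$, with $a_0$ independent of $l$, we have
$$\mathrm{val}\big(v_n^{sN}g(t_a)\big)=\mathrm{const}-o\cdot\mathrm{val}(t_a)<0.$$
These valuations are pairwise distinct. Hence the elements $v_n^{sN}g(t_a)$ with $a_0\le a\le l$ are linearly independent over $\mathbb F_p$ in $A_0[t_l^{-1}]/A_0$. Our subgroup therefore has order at least $p^{l-a_0}$. ∎

**5.3. Lemma.** *For every sufficiently large $q$ there is an $r\ge1$ such that the kernel of*
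$$\pi_q^{\mathbb T}(\mathcal E_l\otimes V\otimes\mathrm{THH}(R))\longrightarrow\pi_q(V\otimes\mathrm{THH}(R))^{hC_{p^{l+r}}}$$
*is finite, of order bounded independently of $l$.*

*Proof.* Write $X=\mathrm{THH}(R)$ and $G=C_{p^{l+r}}$. The map is the composite
$$\pi_q^{\mathbb T}(\mathcal E_l\otimes V\otimes X)\xrightarrow{(1)}\pi_q^G(\mathcal E_l\otimes V\otimes X)\xrightarrow{(2)}\pi_q^G(V\otimes X)\xrightarrow{(3)}\pi_q(V\otimes X)^{hG}.$$

*The map (1) is injective for some $r$ independent of $l$.* Since $\mathbb T/G=S(\lambda^{p^{l+r}})$, the kernel of (1) is the image of the Euler class of $\lambda^{p^{l+r}}$. Take $C_{p^l}$-fixed points and apply the Adams isomorphism for $\mathbb T/C_{p^l}\cong\mathbb T$. The kernel becomes the image, on $\pi_q$, of
$$\Sigma\big(S^{-\lambda^{p^r}}\otimes V\otimes X^{C_{p^l}}\big)_{h\mathbb T}\longrightarrow\Sigma\big(V\otimes X^{C_{p^l}}\big)_{h\mathbb T}.$$
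As $V\otimes X^{C_{p^l}}$ is connective, every class in the source comes from the colimit over $\mathbb CP^q\subset B\mathbb T$. It suffices to choose $r$ so that the map of local systems $S^{-\lambda^{p^r}}\otimes V\to V$ vanishes over $\mathbb CP^q$. This condition does not involve $l$.

The arrow $S^{-\lambda}\otimes V\to V$ is classified by a map from $B\mathbb T$ to the space of arrows of spectra. It lands in the component of the zero arrow $\Sigma^{-2}V\to V$, and it lifts to the universal cover $Z$ of that component. The homotopy groups of $Z$ are finite $p$-groups, because those of $\mathrm{End}(V)$ are. The $p$-th power map of $B\mathbb T$ acts nilpotently on each reduced cohomology group with such coefficients. By induction up the Whitehead tower, the composite
$$\mathbb CP^q\subset B\mathbb T\xrightarrow{p^r}B\mathbb T\to Z$$
is null for large $r$. The pulled back arrow is then constant, hence zero.

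*The kernel of (2) is bounded.* By isotropy separation and the cyclotomic structure, the cofiber of $(\mathcal E_l\otimes X)^G\to X^G$ is
$$(\Phi^{C_{p^{l+1}}}X)^{G/C_{p^{l+1}}}\simeq X^{C_{p^{r-1}}}.$$
So the kernel is a quotient of $\pi_{q+1}(V\otimes X^{C_{p^{r-1}}})$, which does not depend on $l$. This group is finite, because $X$ is connective of finite type and $X^{C_{p^{r-1}}}$ is a finite extension of homotopy orbit spectra of $X$.

*The map (3) is injective for large $q$.* By the iterated pullback formula [NS, Theorem II.4.10], the fiber of $X^G\to X^{hG}$ is a finite extension of homotopy fixed points of the fiber of the Frobenius. After tensoring with $V$, it is therefore truncated by the bound in 3.1(a), whatever $G$ is. ∎

## 6. The Tate ring at the generic point

Let $\mathrm{Tors}_d$ be the torsion subgroup of $\pi_d\mathbb S_{T(n)}$.

**6.1. Proposition.** *Under Hypothesis 5.1, the image of $p^e\,\mathrm{Tors}_d$ in $\pi_d(V\otimes B_k)$ is infinite for every $k$.*

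*Proof.* Choose $N$ so that $q=d+N|v|$ is large enough for Theorem 4.3 and Lemma 5.3. Let $G_l\subset\pi_q(V\otimes\mathbb S^{h\mathbb T})$ be the finite subgroup generated by the classes $p^ev^N\iota\nu_a$ with $a\le l$. By Lemmas 5.2 and 5.3, the order of its image in $\pi_q(V\otimes\mathrm{THH}(R))^{hC_{p^{l+r}}}$ tends to infinity with $l$.

Apply Theorem 4.3 to the finitely many elements of $G_l$. For large $j$, the image of $\theta_j(G_l)$ in $\pi_q(V\otimes B_k)$ is at least as large as the image just considered. Since $v$ is invertible on $V\otimes B_k$, the classes $p^e\iota\theta_j(\nu_a)$ generate arbitrarily large subgroups of $\pi_d(V\otimes B_k)$. We conclude by Remark 2.5. ∎

**6.2. Lemma.** *Let $u\colon\pi_d\mathbb S_{T(n)}\to G$ be a map of $\mathbb Z_p$-modules. Suppose that for every $e$ there is a homomorphism $\phi$ from $G$ to a group killed by a power of $p$, with $\phi u(p^e\,\mathrm{Tors}_d)\ne0$. Then $\mathrm{Im}(u)\otimes\mathbb Q$ has dimension at least $2^{\aleph_0}$ over $\mathbb Q_p$.*

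*Proof.* We inductively choose $y_i\in\mathrm{Tors}_d$ and a homomorphism $\phi_i$ from $G$ to a group killed by some $p^{m_i}$. Given the earlier choices, let $p^{o_i}$ kill $y_1,\dots,y_{i-1}$, and put $e_i=\max(i,m_1,\dots,m_{i-1})$. Then choose $y_i$ and $\phi_i$ with
$$\phi_iu(p^{o_i+e_i+i}y_i)\ne0.$$

Since $\mathbb S_{T(n)}$ is $p$-complete, the $y_i$ define a map $(\bigoplus_i\mathbb S^d)^\wedge_p\to\mathbb S_{T(n)}$. It gives a linear map
$$\Psi\colon\prod_i\mathbb Z_p\to\pi_d\mathbb S_{T(n)},\qquad\Psi(\alpha)=\sum_i\alpha_ip^{e_i}y_i.$$
The terms before the $i$-th are killed by $p^{o_i}$, and the sum of the later terms is divisible by $p^{m_i}$. Thus
$$\phi_iu\big(p^{o_i}\Psi(\alpha)\big)=\alpha_i\,\phi_iu(p^{o_i+e_i}y_i).$$
If $p^r u\Psi(\alpha)=0$, it follows that $p^i$ divides $p^r\alpha_i$ for every $i$. So $\alpha_i\to0$.

Take $2^{\aleph_0}$ infinite subsets of $\mathbb N$ with pairwise finite intersections. No non-trivial linear combination of their indicator sequences tends to zero. Their images under $u\Psi$ are therefore rationally independent. ∎

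**6.3. Theorem.** *For $n\ge2$ and odd $d>0$, the group $\mathrm{Tors}_d$ has unbounded exponent, and $\pi_d\mathbb S_{T(n)}\otimes\mathbb Q$ has dimension $2^{\aleph_0}$ over $\mathbb Q_p$.*

*Proof.* Proposition 6.1 shows that $p^e\,\mathrm{Tors}_d\ne0$ for every $e$. Since $\pi_d(V\otimes B_k)$ is killed by a power of $p$, it also verifies the hypothesis of Lemma 6.2 for $u=\mathrm{id}$. This gives the lower bound.

For the upper bound, $\mathbb S_{T(n)}$ is the limit of a tower of telescopes of finite spectra. These have countable homotopy groups, so $\pi_d\mathbb S_{T(n)}$ has at most $2^{\aleph_0}$ elements by the Milnor sequence. ∎

**6.4. Corollary.** *Let $n\ge2$.*

(a) *The map (1.1) is not a rational equivalence. Thus the localization $\mathcal T\to L_n\mathrm{Sp}$ does not preserve the Tate ring, although it induces a homeomorphism on spectra.*

(b) *The ring $\mathbb t_Y$ is not in the thick subcategory generated by the spectra $L_i^f\mathbb S_p^\wedge$ and $L_i\mathbb S_{K(m)}$, for all $i\ge0$ and $m\ge1$.*

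*Proof.* We have $\mathbb t_Y\otimes\mathbb Q=\mathbb S_{T(n)}\otimes\mathbb Q$, which is unbounded above by Theorem 6.3. The target of (1.1) and the spectra in (b) are rationally bounded above, by (1.2) and Serre's finiteness theorem. ∎

## 7. Examples

We now pass from the sphere to ring spectra with finitely many $\mathbb E_1$-cells. Such rings are compact objects in the category of $\mathbb E_1$-rings. For instance, the Thom spectrum of a loop map on $\Omega Z$, with $Z$ finite and simply connected, has one $\mathbb E_1$-cell for each positive-dimensional cell of $Z$. Taking $Z=SU(m)$ gives $X(m)$, and taking $Z=J_{p^n-1}S^2$ gives $y(n)$.

**7.1. Notation.** Let $V_0$ be finite of type $n$. For a ring spectrum $Q$, let $\mathcal P(Q)$ be the thick subcategory of $Q$-modules generated by $Q\otimes V_0$. It does not depend on $V_0$, by the thick subcategory theorem. It is the category of perfect modules over the endomorphism ring of this generator.

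Consequently, if a filtered system of rings satisfies $\operatorname{colim}Q_i\otimes V_0\simeq Q\otimes V_0$, then $\mathcal P(Q)\simeq\operatorname{colim}\mathcal P(Q_i)$. Objects, morphisms and homotopies then descend to a finite stage. So does the action of a compact $\mathbb E_1$-ring on an object.

**7.2. Remark.** We use this in two situations.

(a) Let $E$ be Lubin–Tate theory of height $n$ over $\mathbb F_{p^n}$. By [DH], $\mathcal P(E)\simeq\operatorname{colim}_U\mathcal P(E^{hU})$, where $U$ runs over the open normal subgroups of the Morava stabilizer group. Each $E^{hU}$ is $K(n)$-locally dualizable [Ro]. So the objects of $\mathcal P(E^{hU})$ are compact as $K(n)$-local spectra.

(b) By 3.3(a) and purity, the $B_k$ form a sequence of commutative ring spectra mapping to $B=\mathcal K(R)$. Local unipotence makes $\operatorname{colim}R_k\to R$ an equivalence modulo $p$. By purity and continuity of $K$-theory, we get $\mathcal P(B)\simeq\operatorname{colim}\mathcal P(B_k)$.

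Angelini-Knoll [AK] proved the telescope conjecture for $K(R)$, so $B$ is $K(n)$-local. Hence $B\otimes L_nV_0\simeq B\otimes V_0$, and $B\otimes-$ sends compact $K(n)$-local spectra into $\mathcal P(B)$.

**7.3. Theorem.** *For $n\ge2$, every $m\ge1$ and every odd $d>0$, the image of*
$$\pi_d\mathbb S_{T(n)}\otimes\mathbb Q\longrightarrow\pi_dL_{T(n)}X(m)\otimes\mathbb Q$$
*has dimension $2^{\aleph_0}$. This image maps to zero in $\pi_dL_{K(n)}X(m)\otimes\mathbb Q$.*

*Proof.* The last statement follows from (1.2). For the first, fix $e$ and choose $V_0$ as in Hypothesis 5.1.

There are $\mathbb E_1$-maps $X(m)\to MU\to E$ [CM], so $X(m)$ acts on $E\otimes V_0$. By 7.2(a), it acts on $M=E^{hU}\otimes V_0$ for some $U$. Let $\eta\colon L_nV_0\to M$ be the unit, and let $\xi\colon C\to L_nV_0$ be its fiber. The object $C$ is compact.

We claim that $\xi$ vanishes in $L_nV_0\otimes MU$. It vanishes in $L_nV_0\otimes E$, hence in $L_nV_0\otimes MU\otimes E$. So it suffices to see that
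$$N\to N\otimes_{MU_*}MU_*E,\qquad N=[C,L_nV_0\otimes MU]_*,$$
is injective. The module $N$ is killed by a power of $I_n$, and $v_n$ acts invertibly on it. By the theorems of Landweber and Lazard, $MU_*E$ is flat over $MU_*$, and $MU_*E/I_n$ is faithfully flat over $v_n^{-1}MU_*/I_n$. Filtering $N$ by powers of $I_n$ proves the claim.

By compactness, $\xi$ vanishes in $L_nV_0\otimes F$ for some finite skeleton $F$ of $MU$. So the unit $L_nV_0\to L_nV_0\otimes F$ factors through $\eta$. Tensor with $B$ and apply 7.2(b). For some $k$, the unit factors as
$$V_0\otimes B_k\to M_k\to V_0\otimes F\otimes B_k,$$
where $M_k$ is an $X(m)$-module.

Put $V=V_0\otimes F$. The map $\mathbb S\to V\otimes B_k$ factors through an $X(m)$-module, so it extends over $X(m)$. Its target is $T(n)$-local, so $\mathbb S_{T(n)}\to V\otimes B_k$ factors through $L_{T(n)}X(m)$. Proposition 6.1 now verifies the hypothesis of Lemma 6.2 for the map $\pi_d\mathbb S_{T(n)}\to\pi_dL_{T(n)}X(m)$. The upper bound comes from Theorem 6.3. ∎

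**7.4. Theorem.** *Let $n\ge2$, and let $\Lambda$ be a compact $\mathbb E_1$-ring that acts on a non-zero object of $\mathcal P(E)$. Then $L_{T(n)}\Lambda$ is not $K(n)$-local. This applies to $\Lambda=y(n)$.*

*Proof.* By 7.2(a), $\Lambda$ acts on a non-zero compact $K(n)$-local spectrum $M$. Every such spectrum generates $L_nV_0$ as a thick subcategory [HS, §12]. By 7.2(b), for some $k$ there is an object $M_k\in\mathcal P(B_k)$ with a $\Lambda$-action that generates $V_0\otimes B_k$.

Suppose that $L_{T(n)}\Lambda$ is $K(n)$-local. The spectrum $M_k$ is $T(n)$-local, so it is a module over this ring and is therefore $L_n$-local. Then $V_0\otimes B_k$ is $L_n$-local, which makes the $T(n)$-local spectrum $B_k$ $K(n)$-local. This contradicts 3.3(c).

It remains to treat $y(n)$. Its $\mathbb E_1$-cells are attached along classes of degrees $0,2,\dots,2p^n-4$, the first of which is $p$ up to a unit. The even commutative ring $E^{h\mu_{p^n-1}}$ has an $\mathbb E_1$-algebra quotient by the regular ideal $I_n$ [An]. This quotient has homotopy $\mathbb F_{p^n}[v_n^{\pm1}]$, in which all the attaching classes vanish. So $y(n)$ maps to it. After extending scalars, $y(n)$ acts on the non-zero object $E/I_n$ of $\mathcal P(E)$. ∎
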